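\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]

\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\rt}{\circ}
\newcommand{\dg}{\mathrm{deg}(\circ)}
\newcommand{\E}[1]{\mathbf{E}\left[ #1 \right]}
\newcommand{\PB}{\mathbb{P}}
\newcommand{\EB}{\mathbb{E}}
\newcommand{\Nq}{\mathcal{N}_q}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}
\newcommand{\Cp}{\mathbb{C}_+}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Absolutely continuous spectrum of unimodular trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\normalsize
We prove that the Markov operator and the Laplacian of every unimodular tree with bounded degrees and average degree larger than 2 have absolutely continuous spectrum. No independence is assumed, and the value 2 is sharp. The same holds for the adjacency operator when the spectral radius is smaller than the average degree, and for the $d$-regular tree with an arbitrary invariant potential of size less than $(\sqrt{d-1}-1)^2$.

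The key step is a resonant delocalization criterion, in the spirit of Aizenman and Warzel, in which the mass transport principle takes the place of independence.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

Kesten \cite{Kesten} showed that the spectral measure of the $d$-regular tree has a density, whose support is the interval $[-2\sqrt{d-1},2\sqrt{d-1}]$. It is the limiting eigenvalue distribution of $d$-regular graphs with few short cycles \cite{McKay}, and the endpoint of the interval is the constant in the Alon-Boppana theorem \cite{Nilli}. Rahman \cite{Rahman} proved that the endpoint remains a lower bound when regularity is replaced by a statistical form of homogeneity. A unimodular tree with no leaves and average degree $d$ has spectral radius at least $2\sqrt{d-1}$, and there is a similar bound for its simple random walk.

Does anything remain of the interval, or of the density? The eigenfunctions of an irregular tree might all be localized, as in the Anderson model at strong disorder, and its spectrum might have measure zero. We show that neither can happen to the Markov operator or the Laplacian of a bounded degree unimodular tree once its average degree exceeds 2. We first review what is known.

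Bordenave, Sen and Vir\'ag \cite{BSV} proved that the expected spectral measure of the adjacency operator of a unimodular tree with at least two ends is not purely atomic, and Salez \cite{Salez} described its atoms. These results leave open whether the continuous part is singular. They also allow every sample of the tree to have pure point spectrum.

Absolutely continuous spectrum is known for periodic trees \cite{Aomoto, ABS} and for their perturbations by independent or weakly correlated randomness. Klein \cite{Klein} treated weak disorder on the regular tree, and other methods followed in \cite{ASW, FHS}. Galton-Watson trees with concentrated offspring distribution are treated in \cite{Keller, Bor, ArB}. Recently Bordiga, Cipolloni and Salvi \cite{BCS} showed that the expected adjacency spectral measure of every supercritical Galton-Watson tree of finite mean has an absolutely continuous part. The work closest to ours is that of Aizenman and Warzel \cite{AW}. For independent potentials with a regular density, they proved that resonances between distant vertices create absolutely continuous spectrum wherever the Lyapunov exponent is less than the logarithm of the branching number. Thus the relevant condition is the failure of the Green function to lie in $\ell^1$, as predicted in \cite{AAT}.

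These proofs use periodicity or some independence between the branches at a vertex. Some such hypothesis is necessary, because a spherically symmetric tree with random branching numbers is non-amenable and yet its Laplacian has pure point spectrum \cite{DS}. We show that unimodularity is enough. In particular, our results apply to the local limit of any deterministic sequence of bounded degree graphs with growing girth and average degree bounded below by a constant larger than 2.

\subsection{Unimodular trees and their operators} \label{sec:unimodular}

A \emph{Jacobi operator} on a tree $T$ is a real symmetric matrix $H$, indexed by the vertices, with $H(x,y) = 0$ unless $x = y$ or $x \sim y$. We assume throughout that there is a deterministic constant $\Delta$ such that
$$\deg(x) \leq \Delta, \qquad |H(x,x)| \leq \Delta, \qquad \Delta^{-1} \leq -H(x,y) \leq \Delta \quad \text{for } x \sim y.$$
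The sign is only a normalization, since on a tree it can be changed by a diagonal unitary.

A function of a vertex, an edge or a path will mean a measurable function of the isomorphism class of $(T,H)$ marked by that object. A random triple $(T,H,\rt)$ with root $\rt$ is \emph{unimodular} if it obeys the mass transport principle
\begin{equation} \label{eqn:MTP}
\mathbf{E} \sum_{x} f(\rt,x) = \mathbf{E} \sum_{x} f(x,\rt) \qquad \text{for all } f \geq 0.
\end{equation}
It follows that a property which almost surely holds at the root almost surely holds at every vertex. See \cite{AL} for the general theory.
\smallskip

\paragraph{\textbf{Examples.}}
Unimodular trees include local limits of finite graphs with few short cycles, clusters of automorphism invariant percolations on a regular tree, and components of invariant spanning forests of Cayley graphs. The operators of main interest are $-A$, where $A$ is the adjacency operator, the Laplacian $\mathcal{L} = \deg - A$, and $\deg^{-1/2}\mathcal{L}\deg^{-1/2}$. The last is unitarily equivalent to the identity minus the Markov operator of simple random walk.
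\smallskip

\paragraph{\textbf{Spectral type.}}
Let $\mu_x$ be the spectral measure of $H$ at $\delta_x \in \ell^2(T)$. We say $H$ \emph{has absolutely continuous spectrum} if some $\mu_x$ has a non-zero absolutely continuous part, and otherwise that $H$ is \emph{singular}. If $H$ has absolutely continuous spectrum with positive probability then the expected spectral measure $\E{\mu_\rt}$ has an absolutely continuous part as well.
\smallskip

\paragraph{\textbf{Two spectra.}}
Let $\lambda(H)$ be the essential infimum of the bottom of the spectrum of $H$ on $\ell^2(T)$. The spectral radius of the tree, as defined in \cite{Rahman}, is $\rho(T) = -\lambda(-A)$. The matrix $H$ also acts on the Hilbert space $L^2$ of functions of a vertex, with norm $\E{f(\rt)^2}^{1/2}$. This action is self-adjoint by \eqref{eqn:MTP}, and we write $\lambda_{\mathrm{inv}}(H)$ for the bottom of its spectrum. For the $d$-regular tree, $\lambda(-A) = -2\sqrt{d-1}$ and $\lambda_{\mathrm{inv}}(-A) = -d$.

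\subsection{Statement of results} \label{sec:theorems}

\begin{theorem} \label{thm:srw}
Let $(T,\rt)$ be a unimodular tree of bounded degree with $\E{\dg} > 2$. Then its Markov operator and its Laplacian have absolutely continuous spectrum with positive probability. More precisely, both do so almost surely on the event that $T$ has infinitely many ends.
\end{theorem}

In particular, these spectra have positive Lebesgue measure. The tree may have leaves, and it need not have a positive Cheeger constant. The value 2 cannot be lowered: the canopy tree \cite{AWc} has average degree 2, and its symmetries split both operators into finite matrices. The theorem is also false for the adjacency operator, which Becker and Oltman \cite{BO} proved to be singular on slightly supercritical percolation clusters of a regular tree.

The next theorem covers the adjacency operator, and general Jacobi operators, when there is a spectral gap.

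\begin{theorem} \label{thm:gap}
I) Jacobi operators: If $(T,H,\rt)$ is unimodular and $\lambda_{\mathrm{inv}}(H) < \lambda(H)$, then $H$ has absolutely continuous spectrum with positive probability.

II) Adjacency operators: This applies to the adjacency operator of a bounded degree unimodular tree if $\rho(T)^2 < \E{\dg^2}$, and so whenever $\rho(T) < \E{\dg}$.

III) Potentials: It applies to $A + V$ for every unimodular potential $V$ with $\|V\|_\infty < \E{\dg} - \rho(T)$. On the $d$-regular tree this means every automorphism invariant random potential with $\|V\|_\infty < (\sqrt{d-1}-1)^2$.
\end{theorem}

The potential in part III may be arbitrarily correlated and may take only two values. The bound is optimal up to a logarithmic factor, since independent uniform potentials localize at strength of order $d \log d$; see \cite{Bapst}.

The last theorem is a consequence for finite graphs. Write $d_{\mathrm{av}}$ for the average degree and $\sigma_j$ for the $j$-th largest absolute value of an adjacency eigenvalue.

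\begin{theorem} \label{thm:finite}
Let $G_n$ be finite connected graphs of bounded degree that converge locally to a tree, with $\lim_n d_{\mathrm{av}}(G_n) > 2$. Let $H_n$ be the Laplacian or the symmetrized Markov operator of $G_n$. If $\limsup_n \sigma_j(G_n) < \lim_n d_{\mathrm{av}}(G_n)$ for some $j$, then $H_n$ may also be the adjacency matrix. There is a $c > 0$ such that the following hold for every $\eps > 0$ and all large $n$.

I) The $\eps$-neighbourhood of the spectrum of $H_n$ has Lebesgue measure at least $c$.

II) In any orthonormal eigenbasis of $H_n$, at least $c|G_n|$ vectors $\psi$ satisfy $\sum_x \psi(x)^2 \ind{|\psi(x)| \leq \eps} \geq c$.
\end{theorem}

\subsection{Outline of the paper}
Section \ref{sec:pre} collects facts about Green functions, Brownian motion and sums over paths. Section \ref{sec:criterion} proves the delocalization criterion, Proposition \ref{prop:main}. Section \ref{sec:proofs} deduces the three theorems.

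The idea is to let the spectral parameter perform a Brownian motion. If $H$ is singular then the Green function across a path is real on the real axis. This forces a resonance: with probability about $e^{-L}$ the Green function is multiplied by $e^{L}$. A sum over paths of its $s$-th power, with $s > 1$, gains from this. We arrange for such a sum to have the largest possible growth rate, so that a gain is a contradiction. The main difficulty is that a resonance near an end of the path is of no use. We therefore cut the path at places that the Brownian motion has never disturbed, and restart the motion from the last time it disturbed the part in between.

\section{Preliminaries} \label{sec:pre}

\subsection{The Green function along a path}

Paths are non-backtracking, $|W|$ is the number of edges of $W$, and a single vertex is a path. For a function $w$ on edges we write $w(W) = \prod_{e \in W} w_e$.

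Let $R(x,y;z) = (H-z)^{-1}(x,y)$, for $z$ in the upper half plane $\Cp$ or real and below the spectrum. For $x \sim y$ let $g_{xy} = |H(x,y)| \, R^{(x)}(y,y)$, where $R^{(x)}$ is the Green function of $H$ restricted to $T \setminus \{x\}$. For a path $W = (x_0, \ldots, x_m)$ put $R_W = R(x_0,x_m)$. The Schur complement formula gives the standard identities
\begin{equation} \label{eqn:schur}
R_W = R(x_0,x_0) \prod_{i=1}^m g_{x_{i-1}x_i}, \qquad |H(x,y)| \, R(x,y) = \frac{g_{xy}g_{yx}}{1 - g_{xy}g_{yx}} \quad \text{for } x \sim y.
\end{equation}
The functions $R(x,x)$ and $g_{xy}$ map $\Cp$ to itself and are positive below the spectrum. We use the branches of the argument that vanish there. For an edge $e = xy$ and a path $W$ define
$$t_e = |g_{xy}g_{yx}|^{1/2}, \qquad \theta_e = \tfrac12 (\arg g_{xy} + \arg g_{yx}), \qquad \theta(W) = \sum_{e \in W} \theta_e, \qquad \Theta_W = \arg R_W.$$
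Applying \eqref{eqn:schur} from both ends of $W$ gives
\begin{equation} \label{eqn:sym}
t(W) = \frac{|R_W|}{|R(x_0,x_0)R(x_m,x_m)|^{1/2}}, \qquad \Theta_W = \theta(W) + \tfrac12(\Theta_{x_0} + \Theta_{x_m}).
\end{equation}
Note that $\log t(W) + i\theta(W)$ is holomorphic. On $\Cp$, extending $W$ by an edge $e$ increases $\Theta_W$ by a number between $0$ and $2\theta_e$. For fixed $z \in \Cp$, both $|R(x,x)|$ and $\theta_e$ are bounded below in terms of $z$ and $\Delta$. Since the resolvent is bounded on $\ell^2(T)$,
\begin{equation} \label{eqn:ward}
\sum_{W \text{ from } x} t(W;z)^2 \leq C(z,\Delta) \qquad \text{for every vertex } x.
\end{equation}

If $I$ is a path with $k$ edges and $x$ is one of its vertices, then
\begin{equation} \label{eqn:endarg}
t(I) \leq 1/2 \quad \text{implies} \quad \Theta_x \leq 12 k\, \theta(I).
\end{equation}
Indeed, some $e \in I$ has $t_e^2 \leq 1 - 1/(2k)$. The second identity in \eqref{eqn:schur} gives $\Theta_e \leq (2 + 2\pi k)\theta_e$, and $\Theta_x \leq \Theta_I \leq \Theta_e + 2\theta(I)$.

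For almost every real $E$, all these Green functions almost surely have finite and non-zero boundary values at $E$. If $H$ is singular then the boundary values are real. Call the edge $e$ \emph{positive} at $E$ if $\Theta_e(E) = 0$. In that case $t_e(E) < 1$ by \eqref{eqn:schur}. All edges of a non-trivial path $W$ are positive if and only if $\Theta_W(E) = 0$. Define
$$u_e(E) = t_e(E)\, \ind{e \text{ is positive at } E}.$$

\subsection{Brownian motion}

Let $B_\tau$ be planar Brownian motion started at $z \in \Cp$ and stopped on the real axis. We reparametrize time so that the exit point is $B_\infty$. The symbols $\PB_z$ and $\EB_z$ refer to this motion, with the tree fixed. The functions above almost surely converge along the motion to their boundary values at $B_\infty$. For this fact, and for L\'evy's theorem that holomorphic images of $B$ are time changed Brownian motions, see \cite{Bass, Davis}.

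\begin{lemma} \label{lem:bm}
Let $X + iY$ be holomorphic on $\Cp$, with $Y > 0$ and $X(z) = 0$. For $a > 0$ and $|p|a \leq \pi/3$,
$$\PB_z\Big[\sup_\tau Y(B_\tau) \geq a\Big] \leq \frac{Y(z)}{a}, \qquad \PB_z\big[|X(B_\infty)| \geq a\big] \leq \frac{2Y(z)}{a}, \qquad \EB_z\Big[e^{pX(B_\infty)} ;\, \sup_\tau Y(B_\tau) \leq a\Big] \leq 2.$$
\end{lemma}

\begin{proof}
The first bound holds because $Y(B_\tau)$ is a positive supermartingale. For the second, Brownian motion from $iy$ reaches the circle of radius $a > y$ before the real axis with probability $\frac{4}{\pi}\arctan(y/a)$. For the third, $e^{pX}\cos(pY)$ is harmonic and is at least $e^{pX}/2$ until $Y$ exceeds $a$.
\end{proof}

For a path $J$ write $X(J) = \log t(J;B_\infty) - \log t(J;B_0)$. The next lemma is the only place where singularity is used. Its first part is a form of Boole's identity, in the Brownian language of \cite{Davis}.

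\begin{lemma}[Resonances] \label{lem:res}
Suppose $H$ is singular. Let $W = (x_0,\ldots,x_m)$ be a path with $\phi = \Theta_W(z) < \pi$. Let $\mathcal{P}$ be the event that $\Theta_W(B_\tau) < \pi$ for all $\tau \leq \infty$, and let $Z = |R_W(B_\infty)/R_W(z)|$.

(i) On $\mathcal{P}$ all edges of $W$ are positive at $B_\infty$, and
$$\PB_z[\mathcal{P},\, Z \in dy] = \frac{\sin \phi}{\pi |y - e^{i\phi}|^2}\, dy \qquad (y > 0).$$

(ii) Given $\eps, \delta' > 0$, for every sufficiently large $r$ there is a $\vartheta_0 > 0$, independent of $H$, $W$ and $z$, with the following property. Suppose $\theta_e(z) \leq \vartheta_0$ for the first $r$ and the last $r$ edges of $W$. Then on $\mathcal{P}$, outside an event of probability $\delta'$,
$$X(J) \leq 1 + \eps |J| \quad \text{for every initial or terminal segment } J \text{ of } W.$$
If also $\Theta_{x_0}(z), \Theta_{x_m}(z) \leq \vartheta_0$, then the conclusion may include $X(W) \geq \log Z - 1$.
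\end{lemma}

\begin{proof}
The process $R_W(B_\tau)/|R_W(z)|$ is a time changed Brownian motion from $e^{i\phi}$. Its final value is real, so it runs at least until it hits the real axis. If the hitting point is negative then $\mathcal{P}$ fails. If it is positive then $\Theta_W$ has reached $0$, which can happen only at time $\infty$, and $\mathcal{P}$ holds. The law of the hitting point is the Poisson kernel. This proves (i).

For (ii) we apply Lemma \ref{lem:bm}. A segment with $|J| \leq r$ violates the bound with probability at most $2r\vartheta_0$. On $\mathcal{P}$ we have $\theta(J) < \pi$ at all times, so any segment violates the bound on $\mathcal{P}$ with probability at most $2e^{-\eps|J|/3}$. Finally, $\log|R(x_0,x_0)|$ changes by more than 1 with probability at most $2\vartheta_0$, and likewise at $x_m$. Sum these probabilities and use \eqref{eqn:sym}.
\end{proof}

\subsection{Sums over paths}

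A \emph{kernel} is a bounded function $K \geq 0$ of paths of a given length $m$. Put
$$\langle K \rangle = \mathbf{E} \sum_{W \text{ from } \rt} K(W).$$
By \eqref{eqn:MTP} we may equally sum over the paths whose $i$-th vertex is the root. A kernel acts on $L^2$, and its norm $\|K\|$ is the supremum of $\langle f(x_0) K(W) h(x_m) \rangle$ over unit vectors $f,h \geq 0$. By H\"older's inequality,
\begin{equation} \label{eqn:holder}
\|K_1^{1-a}K_2^a\| \leq \|K_1\|^{1-a}\|K_2\|^a \qquad \text{for } 0 \leq a \leq 1.
\end{equation}

We also allow kernels to depend on a Brownian path that is independent of the tree. Then $\|K\|$ is the essential supremum of the norm over the Brownian path. For $0 < q \leq 1$ let $\|Y\|_q = (\EB\, Y^q)^{1/q}$, and define
$$\Nq(K) = \sup_{f,h} \big\langle\, \| f(x_0) K(W) h(x_m) \|_q \,\big\rangle.$$
Here $f,h \geq 0$ may depend on the Brownian path, and $\mathbf{E}\,\EB f^2 \leq 1$, $\mathbf{E}\,\EB h^2 \leq 1$. We use three properties.
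\begin{enumerate}
\item[(N1)] $\Nq(K) \leq \|K\|$, with equality if $K$ does not depend on the Brownian path.
\item[(N2)] If $K(W_1W_2W_3) \leq K_1(W_1)K_2(W_2)K_3(W_3)$, where the $W_i$ are consecutive pieces of fixed lengths, then $\Nq(K) \leq \|K_1\|\, \Nq(K_2)\, \|K_3\|$.
\item[(N3)] If $K^q \leq \sum_i \pi_i K_i^q$ with $\pi_i \geq 0$ and $\sum_i \pi_i \leq 1$, then $\Nq(K) \leq \sum_i \pi_i\, \Nq(K_i)$.
\end{enumerate}
The first and third follow from Jensen's inequality. For the second, use $\sum_i \|Y_i\|_q \leq \|\sum_i Y_i\|_q$ to absorb the sums over $W_1$ and $W_3$ into $f$ and $h$.

A \emph{weight} is a bounded non-negative function of undirected edges. Let $w$ and $b$ be weights, where only $w$ may depend on the Brownian path. The \emph{capped} product of $w$ is
$$[w|b](W) = \min_{J \subset W} \; w(J)\, b(W \setminus J),$$
the minimum being over all subpaths $J$, including single vertices. It is at most $\min\{w(W),b(W)\}$, and it equals $w(W)$ if $w \leq b$. If $W$ is the concatenation of $W_1$ and $W_2$ then
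\begin{equation} \label{eqn:cap}
[w|b](W_1)\,[w|b](W_2) \;\leq\; [w|b](W) \;\leq\; b(W_1)\,[w|b](W_2).
\end{equation}
Let $[w|b]_m$ be this kernel on paths of length $m$, and set
$$\gamma_q(w|b) = \limsup_{m \to \infty} \frac1m \log \Nq([w|b]_m).$$
We drop $q$ if $w$ does not depend on the Brownian path, and then we write $\gamma(w) = \gamma(w|w)$. Say $b$ is \emph{$\mu$-admissible} if
$$\Gamma = \sum_{j \geq 0} \Gamma_j < \infty, \qquad \text{where } \; \Gamma_j = e^{-2\mu j} \esssup \sum_{W \text{ from } \rt,\ |W| = j} b(W)^2.$$

The cap lets us join two paths at a common endpoint with little loss from backtracking. Square root thresholds play a similar role in the work of Ab\'ert, Fr\k{a}czyk and Hayes \cite{AFH} on the growth of unimodular trees.

\begin{lemma}[Reflection] \label{lem:refl}
Let $b$ be $\mu$-admissible.

(i) $\gamma_q(w|b) \leq \mu$ if and only if $\Nq([w|b]_m) \leq \Gamma e^{\mu m}$ for every $m$.

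(ii) Suppose $w$ does not depend on the Brownian path and $\gamma(w|b) > \mu$. If $w_j \to w$ in probability at every edge, then $\gamma_q(w_j|b) > \mu$ for all large $j$.
\end{lemma}

\begin{proof}
Let $K = [w|b]$ and fix $m$, $f$ and $h$. For $W$ from $\rt$ put $\Phi(W) = K(W)h(x_m)$ and $\pi(W) = \|f(\rt)\Phi(W)\|_q$. Let $\pi_\rt = \sum_W \pi(W)$ and $\Pi = \mathbf{E}\,\pi_\rt$, and define
$$S = \sum_W \pi(W)^{1-q}\,\Phi(W)^q, \qquad \Pi_2 = \mathbf{E} \sum_{W,W' \text{ from } \rt} \|\Phi(W)\Phi(W')\|_q.$$
Then $\Pi = \mathbf{E}\,\EB[f(\rt)^q S]$. The Cauchy-Schwarz inequality followed by H\"older's inequality gives
$$\Pi^2 \leq \mathbf{E}\,\EB\big[f(\rt)^{2q}\pi_\rt^{1-q}\big] \cdot \mathbf{E} \sum_{W,W'} \Big(\frac{\pi(W)\pi(W')}{\pi_\rt}\Big)^{1-q} \|\Phi(W)\Phi(W')\|_q^q \leq \Pi^{1-q} \cdot \Pi^{1-q}\,\Pi_2^q.$$
Thus $\Pi^2 \leq \Pi_2$.

Suppose $W$ and $W'$ share an initial segment $P$ of exactly $j$ edges. Their remaining parts form a path $W''$ of length $2m-2j$, and $K(W)K(W') \leq b(P)^2K(W'')$ by \eqref{eqn:cap}. Move the root to the branch point and sum over $P$. With $a_m = e^{-\mu m}\Nq([w|b]_m)$, we obtain
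$$a_m^2 \leq \sum_{j \leq m} \Gamma_j\, a_{2m-2j} \leq \Gamma \max_{m' \leq 2m} a_{m'}.$$
If $a_m > \Gamma$ for some $m$, then iterating gives $\max_{m' \leq 2^i m} a_{m'} \geq \Gamma (a_m/\Gamma)^{2^i}$, so $\gamma_q(w|b) > \mu$. This proves (i). Part (ii) follows from (i) and Fatou's lemma, applied at a fixed length with fixed $f$ and $h$.
\end{proof}

\section{A delocalization criterion} \label{sec:criterion}

\begin{proposition} \label{prop:main}
Let $(T,H,\rt)$ be unimodular. Suppose that for each $E$ in a set of positive Lebesgue measure there is a $0$-admissible weight $b$ with $\gamma(u(E)|b) > 0$. Then $H$ has absolutely continuous spectrum with positive probability.
\end{proposition}

For the rest of this section we assume the hypothesis, suppose that $H$ is almost surely singular, and derive a contradiction.

\subsection{An extremal weight} \label{sec:weight}

For $1 < s \leq 2$ put
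$$v_j(E) = \min\{u(E),\, t(E+i/j)\}^s, \qquad M = \esssup_E \, \sup_j \, \gamma(v_j(E)) \leq \log \Delta.$$
We have $v_j(E) \to u(E)^s$ as $j \to \infty$, and $u(E)^s \to u(E)$ as $s \to 1$. By the hypothesis and Lemma \ref{lem:refl}(ii), we can fix $s$ so that $M > 0$. Fix $\alpha, q \in (1/2,1)$ with $s\alpha q > 1$, and set
$$\eps = \frac{\min\{M,1\}}{20}, \qquad \zeta_0 = \frac12 \min\Big\{1 - \frac1s,\, \frac M2\Big\}, \qquad \zeta = (1-\alpha)\zeta_0, \qquad \delta = \frac{\zeta\eps}{2048}.$$

Weights form a separable space under convergence in probability. So for almost every $E_0$, each neighbourhood of $u(E_0)$ contains $u(E)$ for a set of $E$ of positive measure. Choose such an $E_0$ and a $j$ with $M - \delta < \gamma(v_j(E_0)) \leq M$. Let $c$ be the weight $v_j(E_0)$ with all values below $e^{-\Lambda}$ replaced by zero. By \eqref{eqn:ward} and Lemma \ref{lem:refl}(ii), we can fix $\Lambda$ so large that
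$$M - \delta < \gamma(c) \leq M.$$
Note that $c \leq u(E_0)^s \leq 1$ and that $c^{1/s}$ is $0$-admissible. Define
$$w(E) = c^{1-\alpha}u(E)^{s\alpha}, \qquad b = e^{2\eps}c, \qquad b' = e^{\eps}c, \qquad \mu = \esssup_E \gamma(w(E)|b).$$
Since $[w(E_0)|b] \geq c$ on every path, Lemma \ref{lem:refl}(ii) and the choice of $E_0$ give $\mu > M - \delta$. By Lemma \ref{lem:refl}(i), for almost every $E$,
\begin{equation} \label{eqn:apriori}
\| [w(E)|b]_m \| \leq Ce^{\mu m} \qquad \text{for all } m.
\end{equation}

All kernels below vanish on paths with $w(W) = 0$, and we ignore such paths. Put $\xi(J) = \log(w(J)/c(J))$. Then $\xi \leq \Lambda$ on each edge, and $u^s = ce^{\xi/\alpha}$. Divide paths into \emph{blocks} of $k$ edges. For a block $I$ let
$$D_0(I) = \max\{\xi(I),0\} + k\, \ind{c(I) > e^{-Mk/2}},$$
and extend $D_0$ additively to unions of blocks. The next lemma says that paths on which $D_0$ is large contribute little.

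\begin{lemma} \label{lem:thick}
Let $k$ be sufficiently large. For almost every $E$ and every $n$, the kernel $[w|b]\,e^{\zeta D_0}$ on paths of $n$ blocks has norm at most $Ce^{(\mu+2\delta)kn}$.
\end{lemma}

\begin{proof}
Let $0 < a \leq 1$. By \eqref{eqn:holder}, $\gamma(c^{1-a}v_j(E)^a) \leq M$ for all $j$ and almost every $E$. Lemma \ref{lem:refl} then shows that for any $M$-admissible weight $b''$,
\begin{equation} \label{eqn:mixed}
\| [c^{1-a}u(E)^{sa}|b'']_m \| \leq C(b'')\, e^{Mm}.
\end{equation}
Take $a = 1 - 1/s$ and $b'' = c^{1/s}$. The cap has no effect because $u \leq 1$, so the kernel $ce^{a\xi/\alpha}$ on one block has norm at most $Ce^{Mk}$. The same is true of $c$, by Lemma \ref{lem:refl}(i). The kernel $c^2$ is symmetric with bounded row sums, so it has bounded norm. On one block,
$$c\,e^{\zeta_0D_0} \leq c\,e^{2\zeta_0\max\{\xi,0\}} + c\exp\big(2\zeta_0k\,\ind{c > e^{-Mk/2}}\big) \leq 2c + c\,e^{a\xi/\alpha} + c^2e^{Mk}.$$
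The left side therefore has norm at most $Ce^{Mk}$, with $C$ independent of $k$. If $k$ is large then on $n$ blocks $\|ce^{\zeta_0D_0}\| \leq e^{(M+\delta)kn}$. Finally,
$$[w|b]\,e^{\zeta D_0} = \big(c\,e^{\zeta_0D_0}\big)^{1-\alpha}\, \big[u^s \,\big|\, e^{2\eps/\alpha}c\big]^{\alpha}.$$
Apply \eqref{eqn:holder}, then \eqref{eqn:mixed} with $a = 1$, and recall that $M < \mu + \delta$.
\end{proof}

Fix $k$ as in the lemma, with $e^{-Mk/8} \leq 1/4$. In the rest of this section, $C$ depends only on the objects fixed so far.

\subsection{Cutting at undisturbed places}

Four parameters remain to be chosen: a multiple $r$ of $k$, a number $\vartheta > 0$, an integer $\ell \geq 1/\delta$, and the starting point $z$ of the Brownian motion. Put
$$\kappa = \frac{1}{k\ell}, \qquad \beta = \frac{1024\, r\kappa}{\eps}.$$
From now on $u$, $w$ and $D_0$ are evaluated at $E = B_\infty$. Call an edge $e$ \emph{disturbed} if $\sup_\tau \theta_e(B_\tau) > \vartheta$, and let $N(W)$ be the number of disturbed edges in $W$. Call $W$ \emph{quiet} if its first $r$ and last $r$ edges are undisturbed, and $u(I) \leq 1/4$ for its first and last blocks $I$. Define
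\begin{align*}
F(W) &= e^{(\kappa-\mu)|W| - \beta N(W)}\, [w|b](W), \\
F^{\circ}(W) &= e^{(\kappa-\mu)|W| - \beta N(W)}\, [w|b'](W)\, \ind{W \text{ is quiet}}.
\end{align*}
A subscript $n$ indicates paths of $n$ blocks. The factor $e^{\kappa|W|}$ will make $\Nq(F_n)$ unbounded, while the next two lemmas will show that it is bounded.

\begin{lemma} \label{lem:cut}
For $n \geq 8\ell + 2r$ we have $\Nq(F_n) \leq C + C \max_{n/2 \leq n' \leq n} \Nq(F^{\circ}_{n'})$.
\end{lemma}

\begin{proof}
Let $D = D_0 + rN$. Call a path \emph{heavy} if $D(W) \geq \eps|W|/256$. On a heavy path one of $D_0$ and $rN$ is at least $\eps|W|/512$. Using Lemma \ref{lem:thick} in the first case and \eqref{eqn:apriori} in the second, and recalling that $\kappa \leq \delta$, we get
$$\|F_p\, \ind{\text{heavy}}\| \leq Ce^{(\kappa + 2\delta - 4\delta)kp} + Ce^{(\kappa - 2\kappa)kp} \leq Ce^{-p/\ell}.$$
Let $\tilde F_p = F_p$ for $p < 2\ell$, and $\tilde F_p = F_p\, \ind{\text{heavy}}$ otherwise. By \eqref{eqn:apriori}, $\|\tilde F_p\| \leq Ce^{-p/\ell}$ for all $p$.

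Let $W$ have $n$ blocks and not be heavy. Number the block boundaries $0, \ldots, n$. Call a boundary \emph{clean} if $D(J) \leq \eps|J|$ for every union $J$ of consecutive blocks that has this boundary as an endpoint. Let $a$ be the least element of $\{\ell, 2\ell, 4\ell, \ldots\}$ such that, for each $a' \geq a$ in this set, the first $\min\{a',n\}$ blocks have $D \leq \eps ka'/16$. If $a > \ell$ then the first $a/2$ blocks have $D > \eps ka/32$. Hence $a \leq n/8$, since $W$ is not heavy. Also, for $p \in [a,2a)$, either $p < 2\ell$ or the first $p$ blocks form a heavy path.

At least half of the boundaries $p \in [a,2a)$ are clean. Indeed, an interval $J$ from $p$ to $j > 4a$ has $D(J) \leq \eps kj/8 \leq \eps|J|/4$. So only intervals inside the first $4a$ blocks matter, and these blocks have $D \leq \eps ka/4$ in total. By the one-sided maximal inequality, intervals on each side spoil at most $a/4$ boundaries. Therefore the sum of $1/p$ over the clean $p \in [a,2a)$ is at least $1/4$. The same reasoning gives clean boundaries at distance $p'$ from the other end.

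Cut $W$ at two such boundaries into $W_1W_2W_3$. The middle part is quiet. Its first $r$ edges have $D < r$, so they are undisturbed. Its first block has $D_0 \leq \eps k$, so there $u^s = ce^{\xi/\alpha} \leq e^{-Mk/2 + 2\eps k}$, which gives $u \leq 1/4$. The other end is the same.

Any subpath $J$ with an endpoint at a clean boundary satisfies $w(J) \leq e^{\Lambda k}b'(J)$. Hence $w(W_2) \leq e^{2\Lambda k}[w|b'](W_2)$. Testing $[w|b](W)$ on the smallest subpath that contains the minimizers for $W_1$ and $W_3$ gives
$$[w|b](W) \leq e^{2\Lambda k}\,[w|b](W_1)\; w(W_2)\; [w|b](W_3).$$
Thus $F(W) \leq C\tilde F(W_1)F^{\circ}(W_2)\tilde F(W_3)$. Summing over the cuts, every $W$ satisfies
$$F(W)^q \leq F(W)^q\,\ind{\text{heavy}} + C \sum_{\ell \leq p,p' \leq n/4} \frac{e^{-q(p+p')/\ell}}{pp'} \Big( e^{(p+p')/\ell}\, \tilde F_p(W_1)\, F^{\circ}_{n-p-p'}(W_2)\, \tilde F_{p'}(W_3) \Big)^q.$$
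The sum of $e^{-qp/\ell}/p$ over $p \geq \ell$ is bounded independently of $\ell$. The lemma follows from (N1), (N2) and (N3).
\end{proof}

\subsection{The gain from a resonance}

\begin{lemma} \label{lem:gain}
For every $\eps_* > 0$ we can choose $r$, $\vartheta$ and $\ell$ such that, for every $z$ and all sufficiently large $n$,
$$\Nq(F^{\circ}_n) \leq \eps_*\, \Nq(F_n).$$
\end{lemma}

\begin{proof}
Let $\hat p = (1+q)/(1-q)$, $\phi = \pi/(24\hat p)$ and $c_0 = \sin\phi/(8\pi)$. Let $L$ be large. Take $r$ and $\vartheta_0$ from Lemma \ref{lem:res}(ii), with $\eps/2$ in place of $\eps$ and with $\delta' = c_0e^{-L}$. Then choose $\vartheta$, and after it $\ell$, so that
\begin{equation} \label{eqn:params}
12k^2\vartheta \leq \vartheta_0, \qquad (3k\vartheta)^{1/(2\hat p)} \leq e^{-14L}, \qquad \beta/\vartheta \leq c_0e^{-L}.
\end{equation}

Since $\theta_e(z)$ is bounded below, every path of $n$ blocks has $\Theta_W(z) > \phi$ once $n$ is large. Fix the tree, such a path $W$, and the non-negative random variables $f = f(x_0)$ and $h = h(x_m)$. Let $\mathcal{F}_\tau$ be the Brownian filtration and put
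$$f^*_\tau = \sup_{\tau' \leq \tau} \EB\big[f^{1+q} \mid \mathcal{F}_{\tau'}\big]^{1/(1+q)}, \qquad f^* = f^*_\infty,$$
and likewise for $h$. As $1+q < 2$, Doob's inequality gives $\EB[(f^*)^2] \leq C\,\EB[f^2]$. It therefore suffices to prove that
\begin{equation} \label{eqn:goal}
\EB\big[(fF^{\circ}h)^q\big] \leq Ce^{(1-s\alpha q)L}\; \EB\big[(f^*Fh^*)^q\big],
\end{equation}
because $s\alpha q > 1$.

Set $\sigma_0 = 0$. Let $\tau_i$ be the first time after $\sigma_{i-1}$ at which $\Theta_W = \phi$, and let $\sigma_i$ be the first time after $\tau_i$ at which $\Theta_W = 2\phi$. A time that does not occur is $\infty$. If $F^{\circ} > 0$ then $\Theta_W(B_\infty) = 0$, so there is exactly one $i$ with $\tau_i < \infty = \sigma_i$. Write $\PB_i$ and $\EB_i$ for conditioning on $\mathcal{F}_{\tau_i}$, on the event $\tau_i < \infty$. By Lemma \ref{lem:bm}, $\PB_i[\sigma_i = \infty] \geq 1/2$. Below, the increments $X(J)$ are measured from time $\tau_i$.

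Let $w_i = c^{1-\alpha}t(B_{\tau_i})^{s\alpha}$, and let $N_i$ count the edges of $W$ disturbed by time $\tau_i$. Put
$$U_i = e^{(\kappa-\mu)|W| - \beta N_i}\,[w_i|b'](W)$$
if the first $r$ and last $r$ edges are undisturbed at time $\tau_i$, and $U_i = 0$ otherwise. Call $i$ \emph{regular} if $t(I;B_{\tau_i}) \leq 1/2$ for both end blocks $I$. Define the $\mathcal{F}_{\tau_i}$-measurable variable
$$Y_i = f^*_{\tau_i}\, h^*_{\tau_i}\, U_i \quad \text{if } i \text{ is regular}, \qquad Y_i = e^{-14L}\, f^*_{\tau_i}\, h^*_{\tau_i}\, U_i \quad \text{otherwise},$$
with $Y_i = 0$ if $\tau_i = \infty$. We claim that
\begin{align}
\EB_i\big[(fF^{\circ}h)^q ;\, \sigma_i = \infty\big] &\leq 2Y_i^q, \label{eqn:rewind} \\
\PB_i\big[f^*Fh^* \geq e^{s\alpha L - 7}\,Y_i\big] &\geq c_0e^{-L}. \label{eqn:push}
\end{align}
Both are trivial if $U_i = 0$, so suppose $U_i > 0$.

\emph{Proof of \eqref{eqn:rewind}.} Let $J$ be a minimizing subpath for $[w_i|b'](W)$. Then $F^{\circ} \leq U_ie^{s\alpha X(J)}$. On the event $\sigma_i = \infty$ we have $\theta(J) \leq 2\phi$ from time $\tau_i$ on, so Lemma \ref{lem:bm} gives
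$$\EB_i\big[e^{2\hat p q s\alpha X(J)};\, \sigma_i = \infty\big] \leq 2.$$
Note that $2q/(1+q) + 1/\hat p = 1$. By H\"older's inequality, the left side of \eqref{eqn:rewind} is at most
$$\big(f^*_{\tau_i}h^*_{\tau_i}U_i\big)^q\, \big(2\,\PB_i[F^{\circ} > 0]\big)^{1/(2\hat p)}.$$
This settles the regular case. Otherwise $F^{\circ} > 0$ forces $X(I) \leq -\log 2$ for an end block $I$ with $t(I;B_{\tau_i}) > 1/2$. Since $\theta(I;B_{\tau_i}) \leq k\vartheta$, this has probability at most $3k\vartheta$ by Lemma \ref{lem:bm}. Now use \eqref{eqn:params}.

\emph{Proof of \eqref{eqn:push}.} Apply Lemma \ref{lem:res} to the motion restarted at $B_{\tau_i}$. The event $\mathcal{P} \cap \{Z \geq e^L\}$ has probability at least $4c_0e^{-L}$. We remove from it three events, each of probability at most $c_0e^{-L}$.

The first is the exceptional event in Lemma \ref{lem:res}(ii). If $i$ is regular, the last assertion of that lemma applies too, by \eqref{eqn:endarg} and \eqref{eqn:params}. The second is $\{\beta(N - N_i) > 1\}$. Its probability is at most $\beta/\vartheta$, because $\EB_i[N - N_i] \leq \theta(W;B_{\tau_i})/\vartheta \leq 1/\vartheta$ by Lemma \ref{lem:bm}. The third is $\mathcal{P} \cap \{X(W) < -6L\}$, whose probability is at most $2e^{-2L}$ by the same lemma.

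On what remains, all edges of $W$ are positive. Since $s\alpha \leq 2$, every subpath $J$ satisfies
$$s\alpha X(J) \geq s\alpha X(W) - 4 - \eps|W \setminus J|.$$
As $b = e^{\eps}b'$, this gives $[w|b](W) \geq e^{s\alpha X(W) - 4}\,[w_i|b'](W)$, and so $F \geq U_ie^{s\alpha X(W) - 5}$. We have $X(W) \geq L - 1$ if $i$ is regular, and $X(W) \geq -6L$ in any case. This proves \eqref{eqn:push}.

To finish, let $Y = \sup_i Y_i$. The events $\{\tau_i < \infty = \sigma_i\}$ are disjoint, so \eqref{eqn:rewind} gives
$$\EB\big[(fF^{\circ}h)^q\big] \leq 2\sum_i \EB[Y_i^q] \leq 4\sum_i \EB\big[Y_i^q ;\, \tau_i < \infty = \sigma_i\big] \leq 4\,\EB[Y^q].$$
For $y > 0$, apply \eqref{eqn:push} at the first $i$ with $Y_i > y$ to get
$$\PB[Y > y] \leq c_0^{-1}e^L\; \PB\big[f^*Fh^* > e^{s\alpha L - 7}y\big].$$
Integrating against $qy^{q-1}dy$ yields \eqref{eqn:goal}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}

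Choose $r$, $\vartheta$ and $\ell$ by Lemma \ref{lem:gain}, with $\eps_* = 1/(2C)$ for the constant $C$ of Lemma \ref{lem:cut}. For every $z$ and all large $n$,
$$\Nq(F_n) \leq C + \tfrac12 \max_{n' \leq n} \Nq(F_{n'}).$$
Each $\Nq(F_n)$ is finite. Hence $\sup_n \Nq(F_n) < \infty$ for every starting point $z$.

On the other hand, $\gamma(w(E_1)|b) > \mu - \kappa$ for a set of $E_1$ of positive measure. By Fubini's theorem we may choose $E_1$ so that, almost surely and for every edge $e$, the boundary values exist at $E_1$ and $E_1$ is a Lebesgue point of $w_e$. Let $z = E_1 + i\eta$ and
$$\tilde w_e = w_e(B_\infty)\, \ind{e \text{ is undisturbed}}.$$
As $\eta \to 0$, $w_e(B_\infty) \to w_e(E_1)$ in probability. If $w_e(E_1) > 0$ then $\theta_e(z) \to 0$, so by Lemma \ref{lem:bm} the probability that $e$ is disturbed tends to zero. Thus $\tilde w \to w(E_1)$ in probability.

The weight $b$ is $(\mu-\kappa)$-admissible because $\mu - \kappa > 2\eps$. Lemma \ref{lem:refl}(ii) gives $\gamma_q(\tilde w|b) > \mu - \kappa$ for small $\eta$. By \eqref{eqn:cap} and (N2), the growth rate is unchanged if we restrict to lengths divisible by $k$. Now $[\tilde w|b]$ vanishes on paths with a disturbed edge, so
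$$F_n \geq e^{(\kappa-\mu)kn}\,[\tilde w|b]_{kn}.$$
Therefore $\Nq(F_n)$ is unbounded, a contradiction. \qed

\section{Delocalization: proofs of Theorems \ref{thm:srw}, \ref{thm:gap} and \ref{thm:finite}} \label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:gap}}

Let $E' = \lambda_{\mathrm{inv}}(H)$ and $E' < E < \lambda(H)$. Every edge is positive at $E$, so $u(E) = t(E)$. This weight is $0$-admissible, for the same reason that \eqref{eqn:ward} holds. By Proposition \ref{prop:main}, it suffices to show that $\gamma(t(E)) > 0$.

Suppose not. Each $g_{xy}$ is the Stieltjes transform of a positive measure on a fixed compact interval to the right of $E$. Hence $t(E') \leq e^{-\eps}t(E)$ for some deterministic $\eps > 0$, and $\gamma(t(E')) < 0$. By \eqref{eqn:sym}, the norms of the kernels $R_W(E')$ are then summable over the length of $W$. Their sum is a bounded inverse of $H - E'$ on $L^2$. This is impossible, since $E'$ belongs to the spectrum of $H$ on $L^2$. Part I follows.

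For part II take $H = -A$. Since $A$ has non-negative entries, $-\lambda_{\mathrm{inv}}(H)$ is the norm of $A$ on $L^2$. Applying $A$ to the constant function shows that this norm is at least $\E{\dg^2}^{1/2}$.

For part III, the operators $A+V$ and $-A+V$ are unitarily equivalent, and the negative of $A+V$ is $-A-V$. We may therefore take $H = -A+V$ and assume $\E{V(\rt)} \leq 0$. The constant function gives $\lambda_{\mathrm{inv}}(H) \leq -\E{\dg}$, while $\lambda(H) \geq -\rho(T) - \|V\|_\infty$. \qed

\subsection{Proof of Theorem \ref{thm:srw}}

Let $H = \nu^{-1/2}\mathcal{L}\nu^{-1/2}$, where $\nu = 1$ or $\nu = \deg$. Here $\lambda(H)$ may equal $\lambda_{\mathrm{inv}}(H) = 0$, so Theorem \ref{thm:gap} does not suffice. We use random walk to obtain a sum over paths of order one, and a resonance to make it large.

We need the following facts from Aldous and Lyons \cite[Sections 4 and 6]{AL}. A unimodular tree is a mixture of ergodic ones. An ergodic unimodular tree of bounded degree has infinitely many ends if and only if $\E{\dg} > 2$. In that case, under the law $\hat{\mathbf{P}}$ biased by $\dg$, simple random walk $S_0 = \rt, S_1, \ldots$ is stationary, reversible and ergodic, and it has speed $\varsigma = 1 - 2/\E{\dg} > 0$.

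So it is enough to reach a contradiction from the assumption that $T$ is ergodic with infinitely many ends and $H$ is almost surely singular. We do so by verifying the hypothesis of Proposition \ref{prop:main}.

Let $p_n$ be the transition probabilities of the walk. For $\eta > 0$ we have $R(x,y;-\eta) = \sqrt{\nu_x\nu_y}\,(\mathcal{L} + \eta\nu)^{-1}(x,y)$. Since $(\mathcal{L}+\eta\nu)1 = \eta\nu$ and $1 \leq \nu \leq \deg$,
\begin{equation} \label{eqn:walk}
\sum_y R(x,y;-\eta) \leq \frac{C}{\eta}, \qquad R(x,y;-\eta) \geq \frac{1}{\Delta}\sum_{n \geq 0} \frac{p_n(x,y)}{(1+\eta)^{n+1}}.
\end{equation}
The walk is transient, so as $\eta \to 0$ all Green functions increase to finite limits. By \eqref{eqn:schur}, $t_e(0) < 1$. For $\eta \leq 1$, both $R(x,x;-\eta)$ and $t_e(-\eta)$ are bounded below in terms of $\Delta$. Hence \eqref{eqn:sym} and \eqref{eqn:walk} show that
$$b = t(-\eta_0)^{1/2}$$
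is $0$-admissible for any $\eta_0 \in (0,1)$. Write $[x,y]$ for the path from $x$ to $y$.

\begin{lemma} \label{lem:capwalk}
There are $\eta_0, \eps > 0$ such that, almost surely, $e^{\eps|J|}\,t(J;0)/b(J)$ is bounded over the paths $J = [S_0,S_i]$, $i \geq 0$.
\end{lemma}

\begin{proof}
For every $\eps > 0$ we have $\log(t_e(0)/b_e) \leq -4\eps + h_e$, where
$$h_e = \frac12 \log \frac{t_e(0)}{t_e(-\eta_0)} + 4\eps\, \ind{t_e(0) > e^{-8\eps}} \geq 0.$$
Choose first $\eps$ and then $\eta_0$ so small that the mean of $h$ on the edge $S_0S_1$ is less than $2\eps\varsigma$. The sum of $h$ over $J = [S_0,S_i]$ is at most its sum along the first $i$ steps of the walk. By the ergodic theorem this is at most $2\eps\varsigma i$ for large $i$. As $|J|/i \to \varsigma$, the logarithm of the quantity in the lemma tends to $-\infty$.
\end{proof}

Fix this $b$, with admissibility constant $\Gamma$. We choose large numbers $Q$, $L$ and $N$, in that order. Take $r$ and $\vartheta_0$ from Lemma \ref{lem:res}(ii) with $\delta' = e^{-L}$. Put $\eta = 1/N$ and $z = -\eta + i\eta/Q$. Call $W = [x,y]$ \emph{typical} if the following hold.
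\begin{enumerate}
\item[(T1)] $t(J;0) \leq Qe^{-\eps|J|}b(J)$ for every initial or terminal segment $J$.
\item[(T2)] $R(x,x;0) \leq Q$, $R(y,y;0) \leq Q$ and $R_W(-\eta) \leq Q\,R_W(-2\eta)$.
\item[(T3)] $|W| \geq \varsigma N/2$, and $\Theta_x(z)$, $\Theta_y(z)$ and the $\theta_e(z)$ of the first $r$ and last $r$ edges are at most $\vartheta_0$.
\end{enumerate}

Consider $[S_0,S_n]$ for $N \leq n \leq 2N$. Each of its initial segments has the form $[S_0,S_i]$. By Lemma \ref{lem:capwalk} and reversibility, (T1) and the first two bounds of (T2) fail with small probability if $Q$ is large, uniformly in $n$. By \eqref{eqn:walk},
\begin{equation} \label{eqn:occupation}
\sum_{n \leq 2N} p_n(x,y) \leq C\,R(x,y;-2\eta).
\end{equation}
So the probabilities that the last bound of (T2) fails sum over $n$ to at most $CQ^{-1}\,\mathbf{E}\sum_y R(\rt,y;-\eta) \leq CN/Q$. As $N \to \infty$, the Green functions at $z$ converge to their positive values at $0$. By stationarity and positive speed, (T3) therefore holds with probability tending to one.

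Thus, for suitable $Q$ and all large $N$, the probabilities that $[S_0,S_n]$ is typical sum to at least $N/2$. Some length $m \leq 2N$ accounts for at least $1/4$ of this sum. By \eqref{eqn:occupation}, \eqref{eqn:sym} and (T2), on paths of length $m$ we have
\begin{equation} \label{eqn:orderone}
\big\langle t(W;-\eta)\, \ind{W \text{ is typical}} \big\rangle \geq c_Q.
\end{equation}
Here and below $c_Q > 0$ is independent of $L$ and $N$.

\begin{lemma} \label{lem:start}
If $W$ is typical then $c_Q \leq \Theta_W(z) \leq 1$, and $|\log t(J;z) - \log t(J;-\eta)| \leq 1$ for every subpath $J$.
\end{lemma}

\begin{proof}
The function $\Theta_W$ is bounded and vanishes on the negative axis. Its Poisson representation gives
$$(\log R_W)'(z') = \frac1\pi \int_0^\infty \frac{\Theta_W(E)}{(E-z')^2}\, dE.$$
The same formula holds for $\log t(J) + i\theta(J)$, with $\theta(J) \leq \Theta_W$ in the integrand. Let $\mathcal{I} = (\log R_W)'(-\eta)$. Integrating from $-2\eta$ to $-\eta$ and using (T2) gives $\eta\,\mathcal{I}/2 \leq \log Q$. On the segment from $-\eta$ to $z$, both derivatives are at most $\mathcal{I}$ in modulus. So both functions change by at most $2Q^{-1}\log Q \leq 1$ along it.

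For the lower bound, the Schur complement formula gives $\im(-1/g_{xy}) \geq \im z/\Delta$. Also $|g_{xy}(z)| \geq \re g_{xy}(z) \geq g_{xy}(-\eta)/2 \geq 1/C$. Hence $\arg g_{xy}(z) \geq |g_{xy}| \im(-1/g_{xy}) \geq \eta/(CQ)$. Sum this over the at least $\varsigma N/2$ edges of $W$.
\end{proof}

Let $W$ be typical and run Brownian motion from $z$. Let $\mathcal{P}'$ be the event $\mathcal{P} \cap \{Z \leq e^L\}$ with the exceptional event of Lemma \ref{lem:res}(ii) removed. The density of $Z$ on $\mathcal{P}$ is at least $c_Q/y^2$ for $y \geq 1$, so
$$\EB_z[Z ;\, \mathcal{P}'] \geq c_QL - 1.$$
On $\mathcal{P}'$, Lemmas \ref{lem:res} and \ref{lem:start} give $u(W;B_\infty) \geq e^{-2}Z\,t(W;-\eta)$. For an initial or terminal segment $J$, they give with (T1) that
$$u(J;B_\infty) \leq e^{2+\eps|J|}\,t(J;0) \leq e^2Q\,b(J).$$
Hence $[u(B_\infty)|b](W) \geq e^{-6}Q^{-2}Z\,t(W;-\eta)$ on $\mathcal{P}'$. Together with \eqref{eqn:orderone}, this yields
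$$\EB_z \big\langle [u(B_\infty)|b]_m \big\rangle \geq e^{-6}Q^{-2}c_Q\,(c_QL - 1),$$
which exceeds $\Gamma$ when $L$ is large.

Since $\langle K \rangle \leq \|K\|$, we have $\|[u(E)|b]_m\| > \Gamma$ for a set of $E$ of positive measure. For these $E$, Lemma \ref{lem:refl}(i) gives $\gamma(u(E)|b) > 0$. Proposition \ref{prop:main} now contradicts the singularity of $H$. \qed

\subsection{Proof of Theorem \ref{thm:finite}}

The local limit $(T,\rt)$ is unimodular, with $\E{\dg} = \lim_n d_{\mathrm{av}}(G_n) > 2$. The spectral measure at the root is continuous in the local topology on bounded degree graphs. So the eigenvalue distributions of $H_n$ converge weakly to $\E{\mu_\rt}$. In the adjacency case this implies $\rho(T) \leq \liminf_n \sigma_j(G_n) < \E{\dg}$.

By Theorems \ref{thm:srw} and \ref{thm:gap}, we can choose $c > 0$ so that the expected mass of the absolutely continuous part of $\mu_\rt$ is at least $3c$, and the support of $\E{\mu_\rt}$ has measure at least $c$. For large $n$ this support lies within $\eps$ of the spectrum of $H_n$. This proves part I.

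For part II, let $\Psi(\mu)$ be the total mass of the atoms of $\mu$ that have mass at least $\eps^2$. This function is upper semicontinuous on probability measures on a compact interval. Let $\mu^n_x$ be the spectral measure of $H_n$ at $x$. Summing over the eigenbasis,
$$\limsup_n \frac{1}{|G_n|} \sum_\psi \sum_x \psi(x)^2\, \ind{|\psi(x)| > \eps} \leq \limsup_n \frac{1}{|G_n|} \sum_x \Psi(\mu^n_x) \leq \E{\Psi(\mu_\rt)} \leq 1 - 3c.$$
So for large $n$ the sums in part II, which lie in $[0,1]$, have average at least $2c$. A proportion $c$ of them are therefore at least $c$. \qed

\section{Future directions}

The example of \cite{BO} has leaves. Does the adjacency operator of every bounded degree unimodular tree with minimum degree at least 3 have absolutely continuous spectrum? Our proof uses paths of positive edges, along which the arguments of the Green functions add without cancellation. Near the centre of the adjacency spectrum both signs occur, and a new idea seems to be needed. The same obstacle stands in the way of extending the criterion of \cite{AW} to all unimodular operators at all energies.

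The proof is by contradiction, and it neither locates the absolutely continuous spectrum nor bounds its size. It would be interesting to know whether the constant $c$ in Theorem \ref{thm:finite} can be taken to depend only on the maximum degree, the average degree and, for the adjacency matrix, the spectral gap. We also expect Theorem \ref{thm:srw} to hold for unbounded degrees of finite mean.

\begin{thebibliography}{99}

\bibitem{AFH} M.~Ab\'ert, M.~Fr\k{a}czyk and B.~Hayes, \emph{Growth dichotomy for unimodular random rooted trees}, arXiv:2312.04611.

\bibitem{AAT} R.~Abou-Chacra, P.~W.~Anderson and D.~J.~Thouless, \emph{A selfconsistent theory of localization}, J. Phys. C \textbf{6} (1973), 1734--1752.

\bibitem{ASW} M.~Aizenman, R.~Sims and S.~Warzel, \emph{Stability of the absolutely continuous spectrum of random Schr\"odinger operators on tree graphs}, Probab. Theory Related Fields \textbf{136} (2006), 363--394.

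\bibitem{AWc} M.~Aizenman and S.~Warzel, \emph{The canopy graph and level statistics for random operators on trees}, Math. Phys. Anal. Geom. \textbf{9} (2006), 291--333.

\bibitem{AW} M.~Aizenman and S.~Warzel, \emph{Resonant delocalization for random Schr\"odinger operators on tree graphs}, J. Eur. Math. Soc. \textbf{15} (2013), 1167--1222.

\bibitem{AL} D.~Aldous and R.~Lyons, \emph{Processes on unimodular random networks}, Electron. J. Probab. \textbf{12} (2007), 1454--1508.

\bibitem{Aomoto} K.~Aomoto, \emph{Point spectrum on a quasi homogeneous tree}, Pacific J. Math. \textbf{147} (1991), 231--242.

\bibitem{ArB} A.~Arras and C.~Bordenave, \emph{Existence of absolutely continuous spectrum for Galton-Watson random trees}, Comm. Math. Phys. \textbf{403} (2023), 495--527.

\bibitem{ABS} N.~Avni, J.~Breuer and B.~Simon, \emph{Periodic Jacobi matrices on trees}, Adv. Math. \textbf{370} (2020), 107241.

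\bibitem{Bapst} V.~Bapst, \emph{The large connectivity limit of the Anderson model on tree graphs}, J. Math. Phys. \textbf{55} (2014), 092101.

\bibitem{Bass} R.~F.~Bass, \emph{Probabilistic Techniques in Analysis}, Springer, 1995.

\bibitem{BO} S.~Becker and I.~Oltman, \emph{Quantum percolation conjecture on regular trees}, arXiv:2609.38017.

\bibitem{Bor} C.~Bordenave, \emph{On quantum percolation in finite regular graphs}, Ann. Henri Poincar\'e \textbf{16} (2015), 2465--2497.

\bibitem{BSV} C.~Bordenave, A.~Sen and B.~Vir\'ag, \emph{Mean quantum percolation}, J. Eur. Math. Soc. \textbf{19} (2017), 3679--3707.

\bibitem{BCS} E.~Bordiga, G.~Cipolloni and M.~Salvi, \emph{Sharp threshold for the emergence of absolutely continuous spectrum in Galton-Watson trees}, arXiv:2612.26946.

\bibitem{DS} D.~Damanik and S.~Sukhtaiev, \emph{Anderson localization for radial tree graphs with random branching numbers}, J. Funct. Anal. \textbf{277} (2019), 418--433.

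\bibitem{Davis} B.~Davis, \emph{Brownian motion and analytic functions}, Ann. Probab. \textbf{7} (1979), 913--932.

\bibitem{FHS} R.~Froese, D.~Hasler and W.~Spitzer, \emph{Absolutely continuous spectrum for the Anderson model on a tree: a geometric proof of Klein's theorem}, Comm. Math. Phys. \textbf{269} (2007), 239--257.

\bibitem{Keller} M.~Keller, \emph{Absolutely continuous spectrum for multi-type Galton Watson trees}, Ann. Henri Poincar\'e \textbf{13} (2012), 1745--1766.

\bibitem{Kesten} H.~Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. \textbf{92} (1959), 336--354.

\bibitem{Klein} A.~Klein, \emph{Extended states in the Anderson model on the Bethe lattice}, Adv. Math. \textbf{133} (1998), 163--184.

\bibitem{McKay} B.~D.~McKay, \emph{The expected eigenvalue distribution of a large regular graph}, Linear Algebra Appl. \textbf{40} (1981), 203--216.

\bibitem{Nilli} A.~Nilli, \emph{On the second eigenvalue of a graph}, Discrete Math. \textbf{91} (1991), 207--210.

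\bibitem{Rahman} M.~Rahman, \emph{A lower bound on the spectrum of unimodular networks}, arXiv:1609.02209.

\bibitem{Salez} J.~Salez, \emph{Spectral atoms of unimodular random trees}, J. Eur. Math. Soc. \textbf{22} (2020), 345--363.

\end{thebibliography}

\end{document}
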